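\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Dn}{D_{\ell_2^2\to\ell_1}(n)}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Bilu--Linial Stable Instances of Max Cut:\\ A Short Self-Contained Proof}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Makarychev, Makarychev, and Vijayaraghavan proved that the semidefinite relaxation of Max Cut with triangle
inequalities is integral on $\gamma$-stable instances once $\gamma\geq\Dn$, the worst $\ell_1$ distortion of an
$n$-point metric of negative type. Together with the embedding theorem of Arora, Lee, and Naor, this gave a robust
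exact algorithm for $\gamma\geq c\sqrt{\log n}\log\log n$. Almost all of the difficulty lies in the embedding theorem.

We give a short proof of the whole result, including the embedding theorem. It works for
$\gamma\geq c\sqrt{\log n}$, which is the optimal order for this relaxation and was first reached through the work of
Chang, Naor, and Ren. The embedding is given by an explicit formula. Its analysis takes about two pages and uses
Jensen's inequality and one Gaussian integration by parts. It needs neither the Arora--Rao--Vazirani structure theorem
nor a theorem on gluing scales.
\end{abstract}

\section{Introduction}\label{sec:intro}

The weights in a partitioning problem often come from imprecise measurements. An optimal partition is then of interest
only if it survives moderate errors in the weights. Bilu and Linial~\cite{BL} asked whether instances with this property
are easier than worst-case ones. They focused on Max Cut, in which we split the vertices of a weighted graph into two
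parts so that the edges between the parts weigh as much as possible.

\begin{definition}[Stability~\cite{BL}]\label{def:stable}
Let $G=(V,E,w)$ be a graph with non-negative edge weights, and let $\gamma\geq 1$. We call $G$ $\gamma$-stable if some
cut $(S,\bar S)$ is the only maximum cut for all weights $w'$ with $w\leq w'\leq\gamma w$.
\end{definition}

Bilu and Linial solved $\gamma$-stable instances on $n$ vertices in polynomial time for $\gamma\geq cn$. Bilu, Daniely,
Linial, and Saks~\cite{BDLS} lowered the requirement to $c\sqrt n$. Makarychev, Makarychev, and
Vijayaraghavan~\cite{MMV} then showed that a semidefinite program (SDP) is integral when $\gamma\geq\Dn$. They obtained
the threshold $c\sqrt{\log n}\log\log n$ by quoting the bound of Arora, Lee, and Naor~\cite{ALN} on $\Dn$. They also
showed that integrality can fail when $\gamma<D_{\ell_2^2\to\ell_1}(n/2)$. Thus every proof of their threshold must, in
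effect, bound this distortion.

The earlier bounds have long proofs. The one in~\cite{ALN} rests on the structure theorem of Arora, Rao, and
Vazirani~\cite{ARV}, which is proved by chaining random matchings (see also Lee~\cite{Lee} and
Rothvoss~\cite{Rothvoss}). It adds a reweighting argument of Chawla, Gupta, and R\"acke~\cite{CGR} and a gluing theorem
that builds on the measured descent method of Krauthgamer, Lee, Mendel, and Naor~\cite{KLMN}. Chang, Naor, and
Ren~\cite{CNR} removed the $\log\log n$ factor by refining the chaining argument so that it depends only on local volume
growth, and then applying measured descent. Their bound $\Dn=O(\sqrt{\log n})$ matches the lower bound of Naor and
Young~\cite{NY}.

\paragraph{Our Results.}
We prove the main theorem of~\cite{MMV} without any of these tools. For $n\geq2$ we show the following.
\begin{enumerate}
\item The SDP is integral on $\gamma$-stable instances with $\gamma\geq\Dn$ (Theorem~\ref{thm:integral}).
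\item $\Dn\leq 2^{16}\sqrt{\ln n}$ (Theorem~\ref{thm:embedding}).
\end{enumerate}
As a consequence, there is a robust polynomial-time algorithm for $\gamma\geq 2^{17}\sqrt{\ln n}$
(Corollary~\ref{cor:algorithm}). We have not optimized the constants.

Our proof of the first statement is the argument of~\cite{MMV}, condensed to a few lines. The second statement is, up
to the constant, due to~\cite{CNR}. Our contribution is its proof, which to our knowledge is new.

\subsection{Overview of Techniques}

Suppose that $d(u,v)=\|x_u-x_v\|^2$ satisfies the triangle inequality, and let $g$ be a Gaussian vector. The projection
$u\mapsto\langle g,x_u\rangle$ separates points well, but it can have a huge Lipschitz constant with respect to $d$. We
replace it with the soft maximum
$$f_\lambda(u)=\ln\sum_z \exp\bigl(\sqrt\lambda\,\langle g,x_z\rangle-2\lambda d(u,z)\bigr),$$
which is $2\lambda$-Lipschitz for every $g$. To see that $f_\lambda$ still separates points, we compute its correlation
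with $g$. Integration by parts shows that $\E[g f_\lambda(u)]$ is $\sqrt\lambda$ times a weighted average of the vectors
$x_z$. Jensen's inequality shows that this average is close to $x_u$. The error is controlled by a number
$h_\lambda(u)$, which measures how fast balls around $u$ grow at radius about $1/\lambda$. This calculation takes the
place of chaining.

For each dyadic $\lambda$, we then represent $u$ by a tent function on the real line, with height $h_\lambda(u)$ and
center $f_{2\lambda}(u)$. The heights add up to at most $\ln n$, which bounds the expansion. Every pair of points has a
last scale at which one of its two tents is tall. Growth at the next scale is slow, so the two centers are far apart,
and this bounds the contraction.

Several ingredients have precedents. The function $f_\lambda$ is a smoothed form of McShane's Lipschitz
envelope~\cite{McShane}. Maxima of a Gaussian projection over neighborhoods are central to Rothvoss's
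analysis~\cite{Rothvoss}, where they are estimated by chaining. Applying integration by parts and Jensen's inequality to
a log-partition function is routine in spin glass theory~\cite{Talagrand}. Weighting scales by local growth, so that the
weights telescope, is the idea behind measured descent~\cite{KLMN}. Finally, Lemma~\ref{lem:scale} plays the role of the
local growth theorem of~\cite{CNR}, which is the closest earlier work.

\subsection{Outline}
Section~\ref{sec:prelims} sets up the relaxation and the notation. Section~\ref{sec:algorithm} proves integrality and
gives the algorithm. Section~\ref{sec:embedding} proves the embedding theorem, and Section~\ref{sec:discussion} comments
on the proof. Appendix~\ref{sec:precision} deals with the numerical precision of the SDP solver.

\section{Preliminaries}\label{sec:prelims}

As in~\cite{MMV}, we work with the relaxation of Goemans and Williamson~\cite{GW} strengthened by triangle
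inequalities. It has a unit vector $\bar u$ for each $u\in V$:
\begin{align*}
\text{maximize }\ &\frac14\sum_{(u,v)\in E}w_{uv}\|\bar u-\bar v\|^2\\
\text{subject to }\ &\|x-y\|^2+\|y-z\|^2\geq\|x-z\|^2\qquad\text{for all }x,y,z\in\{\pm\bar u:u\in V\}.
\end{align*}
A solution is \emph{integral} if its vectors are all equal up to sign. The signs then define a cut whose weight is the
value of the solution, and every cut arises in this way. The relaxation is \emph{integral} if all its optimal solutions
are. An algorithm is \emph{robust}~\cite{RS} if its output is always either a maximum cut or the symbol $\perp$, and is
never $\perp$ on a $\gamma$-stable instance.

\paragraph{Metrics of Negative Type and Cuts.}
We allow distinct points of a metric space to be at distance zero. A metric $d$ on a finite set $V$ has \emph{negative
type} if $d(u,v)=\|x_u-x_v\|^2$ for some Euclidean vectors $x_u$. For $A\subset V$, let
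$\delta_A(u,v)=|\mathbf 1_A(u)-\mathbf 1_A(v)|$. An \emph{$\ell_1$ metric} is a combination $\rho=\sum_A c_A\delta_A$
with $c_A\geq0$, where $A$ ranges over the non-empty proper subsets of $V$. This agrees with the usual definition,
because $|a-b|=\int_\R|\mathbf 1_{a>t}-\mathbf 1_{b>t}|\,dt$. We write $\Dn$ for the least $D$ such that every negative
type metric $d$ on $n$ points admits an $\ell_1$ metric $\rho$ with $\rho\leq d\leq D\rho$.

\paragraph{Gaussian Vectors.}
Let $g$ be a standard Gaussian vector in $\R^m$. We use two textbook identities. The first is
$\E\, e^{\langle g,x\rangle}=e^{\|x\|^2/2}$. The second is integration by parts:
$\E[g\,\varphi(g)]=\E[\nabla\varphi(g)]$ for every smooth $\varphi:\R^m\to\R$ with bounded gradient. We also need the
following standard fact.

\begin{fact}\label{fact:l2}
The distances between finitely many points $(y_u)_{u\in V}$ of a Hilbert space form an $\ell_1$ metric.
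\end{fact}
\begin{proof}
We may assume that $y_u\in\R^m$. Put $A_t=\{z:\langle g,y_z\rangle>t\}$. Then
$\sqrt{2/\pi}\,\|y_u-y_v\|=\E|\langle g,y_u-y_v\rangle|=\E\int_\R\delta_{A_t}(u,v)\,dt$.
\end{proof}

\section{Algorithm for Max Cut}\label{sec:algorithm}

In this section, we reduce integrality to the embedding problem, following~\cite{MMV}.

\begin{theorem}\label{thm:integral}
If an $n$-vertex instance of Max Cut is $\gamma$-stable and $\gamma\geq\Dn$, then its SDP relaxation is integral.
\end{theorem}
\begin{proof}
Let $(S,\bar S)$ be the maximum cut and $\OPT$ its weight. Let $E^+$ be the set of edges it cuts, and let
$E^-=E\setminus E^+$. For a metric $\rho$, put $W^\pm(\rho)=\sum_{(u,v)\in E^\pm}w_{uv}\,\rho(u,v)$. If we multiply the
weights in $E^-$ by $\gamma$ and then move every vertex of a set $A$ to the other side, the weight of the cut changes by
$\gamma W^-(\delta_A)-W^+(\delta_A)$. So stability gives
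\begin{equation}\label{eq:stable}
W^+(\delta_A)>\gamma\, W^-(\delta_A)\qquad\text{whenever }\varnothing\neq A\neq V.
\end{equation}

Take any feasible solution, and set $x_u=\bar u$ for $u\in S$ and $x_u=-\bar u$ for $u\in\bar S$. By the constraints,
$d(u,v)=\|x_u-x_v\|^2$ is a metric of negative type. Let $D=\Dn$, and choose $\rho=\sum_Ac_A\delta_A$ with
$\rho\leq d\leq D\rho$. Since $\|\bar u-\bar v\|^2$ equals $4-d(u,v)$ on $E^+$ and $d(u,v)$ on $E^-$, the value
$\mathrm{val}$ of the solution satisfies
\begin{equation}\label{eq:loss}
4(\OPT-\mathrm{val})=W^+(d)-W^-(d)\geq\sum_Ac_A\bigl(W^+(\delta_A)-D\,W^-(\delta_A)\bigr).
\end{equation}
Each bracket is positive by~\eqref{eq:stable}. An optimal solution has $\mathrm{val}\geq\OPT$, so for it every $c_A$ is
zero. Then $d=0$, which means that all $x_u$ coincide and the solution is integral.
\end{proof}

\begin{corollary}\label{cor:algorithm}
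Max Cut has a robust polynomial-time algorithm for $\gamma$-stable instances with $\gamma\geq2^{17}\sqrt{\ln n}$. Under
the convention of~\cite{MMV} that the SDP is solved exactly, $\gamma\geq\Dn$ suffices.
\end{corollary}
\begin{proof}
Find an optimal SDP solution. If it is integral, output its cut, which is maximum because its weight equals the SDP
optimum. If not, output $\perp$. Theorem~\ref{thm:integral} rules out $\perp$ on $\gamma$-stable instances with
$\gamma\geq\Dn$. Appendix~\ref{sec:precision} shows that an approximate SDP solution is enough when $\gamma\geq2\Dn$,
and $2\Dn\leq2^{17}\sqrt{\ln n}$ by Theorem~\ref{thm:embedding}.
\end{proof}

\section{Embedding Metrics of Negative Type}\label{sec:embedding}

It remains to bound $\Dn$. Throughout this section, $d(u,v)=\|x_u-x_v\|^2$ is a metric of negative type on a set $V$ of
$n\geq2$ points, with $x_u\in\R^m$, and $g$ is a standard Gaussian vector in $\R^m$.

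\begin{theorem}\label{thm:embedding}
There is a map $F$ from $V$ to a Hilbert space such that, for all $u,v\in V$,
$$2^{-12}\,d(u,v)\leq\|F(u)-F(v)\|\leq14\sqrt{\ln n}\;d(u,v).$$
Hence, by Fact~\ref{fact:l2}, $\Dn\leq2^{16}\sqrt{\ln n}$.
\end{theorem}

For $\lambda>0$ and $u\in V$, define
\begin{gather*}
H_\lambda(u)=\ln\sum_{z\in V}e^{-\lambda d(u,z)},\qquad\qquad h_\lambda(u)=H_\lambda(u)-H_{2\lambda}(u),\\
f_\lambda(u)=\ln\sum_{z\in V}e^{\sqrt\lambda\,\langle g,x_z\rangle-2\lambda d(u,z)}.
\end{gather*}
Of these, only $f_\lambda$ is random. Let $\Lambda=\{2^j:j\in\mathbb Z\}$. Since $H_\lambda(u)$ lies in $[0,\ln n]$ and
is non-increasing in $\lambda$,
\begin{equation}\label{eq:telescope}
h_\lambda(u)\geq0\qquad\text{and}\qquad\sum_{\lambda\in\Lambda}h_\lambda(u)\leq\ln n.
\end{equation}
Replacing $u$ with $v$ changes each $d(u,z)$ by at most $d(u,v)$. Therefore, for every $g$,
\begin{equation}\label{eq:lipschitz}
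|h_\lambda(u)-h_\lambda(v)|\leq3\lambda\, d(u,v)\qquad\text{and}\qquad
|f_\lambda(u)-f_\lambda(v)|\leq2\lambda\, d(u,v).
\end{equation}

\subsection{A Single Scale}

We first show that $f_\lambda$ separates two points whenever $h_\lambda$ is small at both.

\begin{lemma}\label{lem:scale}
If $h_\lambda(u)+h_\lambda(v)\leq\lambda\, d(u,v)/16$, then
$\E\bigl[(f_\lambda(u)-f_\lambda(v))^2\bigr]\geq\lambda\, d(u,v)/4$.
\end{lemma}
\begin{proof}
We claim that for every point $u$,
\begin{equation}\label{eq:correlation}
\bigl\|\E[g\,f_\lambda(u)]-\sqrt\lambda\,x_u\bigr\|^2\leq2h_\lambda(u).
\end{equation}
Write $t_z=\lambda d(u,z)$ and $\xi_z=\sqrt\lambda\,\langle g,x_z-x_u\rangle$, so that $\E\,\xi_z=0$ and
$\E\,e^{\xi_z}=e^{t_z/2}$. The gradient of $f_\lambda(u)$ with respect to $g$ is $\sqrt\lambda\sum_zp_zx_z$, where $p$ is
the probability vector with $p_z$ proportional to $e^{\xi_z-2t_z}$. This gradient is bounded, so integration by parts
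gives
$$\E[g\,f_\lambda(u)]-\sqrt\lambda\,x_u=\E\sum_zp_z\sqrt\lambda\,(x_z-x_u).$$
By Jensen's inequality, the squared norm of this vector is at most $\E\sum_zp_zt_z$. Next,
\begin{align*}
\frac12\,\E\sum_zp_zt_z&\leq\E\ln\sum_zp_ze^{t_z/2}
=\E\ln\sum_ze^{\xi_z-3t_z/2}-\E\ln\sum_ze^{\xi_z-2t_z}\\
&\leq\ln\sum_ze^{-t_z}-\ln\sum_ze^{-2t_z}=h_\lambda(u).
\end{align*}
The first inequality is concavity of the logarithm. In the second, we applied Jensen's inequality to each of the two
expectations: to the first using concavity of the logarithm and $\E\,e^{\xi_z}=e^{t_z/2}$, and to the second using
convexity of $\xi\mapsto\ln\sum_ze^{\xi_z-2t_z}$ and $\E\,\xi_z=0$. This proves~\eqref{eq:correlation}.

Now let $Y=f_\lambda(u)-f_\lambda(v)$. For every unit vector $\theta$, the Cauchy--Schwarz inequality gives
$\E[\langle g,\theta\rangle Y]\leq(\E Y^2)^{1/2}$. Using this, and then~\eqref{eq:correlation} at $u$ and at $v$, we get
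\begin{align*}
(\E Y^2)^{1/2}\geq\|\E[gY]\|&\geq\sqrt\lambda\,\|x_u-x_v\|-\sqrt{2h_\lambda(u)}-\sqrt{2h_\lambda(v)}\\
&\geq\sqrt{\lambda\, d(u,v)}-2\sqrt{h_\lambda(u)+h_\lambda(v)}\geq\tfrac12\sqrt{\lambda\, d(u,v)}.\qedhere
\end{align*}
\end{proof}

\subsection{Combining the Scales}

For $a\geq0$ and $y\in\R$, let $T_{a,y}(s)=\max(a-|s-y|,\,0)$. This is the tent of height $a$ centered at $y$.

\begin{lemma}\label{lem:tent}
If $a\geq b\geq0$ and $\Delta=|y-y'|$, then
$$\frac a2\,\min\Bigl(\frac a2,\Delta\Bigr)^2\leq\int_\R\bigl(T_{a,y}(s)-T_{b,y'}(s)\bigr)^2\,ds
\leq2(a+b)\,(a-b+\Delta)^2.$$
\end{lemma}
\begin{proof}
The two tents differ by at most $a-b+\Delta$ at each point, and both vanish outside a set of measure $2(a+b)$. This
gives the upper bound. For the lower bound, assume by symmetry that $y\geq y'$. At $s=y+t$ with $0\leq t\leq a/2$, the
first tent equals $a-t$ and the second is at most $\max(a-t-\Delta,0)$. So they differ by at least
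$\min(a-t,\Delta)\geq\min(a/2,\Delta)$.
\end{proof}

With the two lemmas in hand, we can write down the embedding.

\begin{proof}[Proof of Theorem~\ref{thm:embedding}]
Let $F(u)$ be the function of $\lambda\in\Lambda$, $g\in\R^m$ and $s\in\R$ given by
$$F(u)(\lambda,g,s)=\frac1\lambda\,T_{h_\lambda(u),\,f_{2\lambda}(u)}(s),$$
and use the $L_2$ norm $\|\Phi\|^2=\sum_{\lambda\in\Lambda}\E\int_\R\Phi(\lambda,g,s)^2\,ds$. The upper bound below shows
that all differences $F(u)-F(v)$ have finite norm. So, after subtracting $F(u_0)$ for a fixed point $u_0$, the map takes
values in a Hilbert space. Fix $u$ and $v$, and let $r=d(u,v)$.

\medskip
\textbf{Upper bound.} By~\eqref{eq:lipschitz}, the heights of the two tents at scale $\lambda$ differ by at most
$3\lambda r$, and their centers differ by at most $4\lambda r$. Lemma~\ref{lem:tent} and~\eqref{eq:telescope} give
$$\|F(u)-F(v)\|^2\leq\sum_{\lambda\in\Lambda}2\bigl(h_\lambda(u)+h_\lambda(v)\bigr)(7r)^2\leq196\,r^2\ln n.$$

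\textbf{Lower bound.} We may assume that $r>0$. Consider the condition
\begin{equation}\label{eq:critical}
h_\lambda(u)+h_\lambda(v)\geq\lambda r/16.
\end{equation}
It fails for all large $\lambda$, since the left side is at most $2\ln n$. It holds for all small $\lambda$, since
$H_\lambda(u)=\ln n-\frac\lambda n\sum_zd(u,z)+O(\lambda^2)$ as $\lambda\to0$, and therefore
$$\lim_{\lambda\to0}\frac{h_\lambda(u)+h_\lambda(v)}{\lambda}=\frac1n\sum_z\bigl(d(u,z)+d(v,z)\bigr)\geq r.$$
Let $\lambda$ be the largest element of $\Lambda$ that satisfies~\eqref{eq:critical}. Put
$a=\max(h_\lambda(u),h_\lambda(v))$ and $\Delta=|f_{2\lambda}(u)-f_{2\lambda}(v)|$. Then
$$a\geq\lambda r/32,\qquad\Delta\leq4\lambda r,\qquad\E\Delta^2\geq\lambda r/2.$$
The first inequality follows from~\eqref{eq:critical} and the second from~\eqref{eq:lipschitz}. The third is
Lemma~\ref{lem:scale} at scale $2\lambda$, where~\eqref{eq:critical} fails. The first two imply
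$\min(a/2,\Delta)\geq\Delta/256$. Keeping only the scale $\lambda$ and applying Lemma~\ref{lem:tent}, we obtain
\[
\|F(u)-F(v)\|^2\geq\frac1{\lambda^2}\cdot\frac a2\cdot\frac{\E\Delta^2}{256^2}
\geq\frac1{\lambda^2}\cdot\frac{\lambda r}{64}\cdot\frac{\lambda r}{2^{17}}=2^{-23}r^2.\qedhere
\]
\end{proof}

\section{Discussion}\label{sec:discussion}

The proof uses the two parts of the SDP separately. The triangle inequalities give the Lipschitz
bounds~\eqref{eq:lipschitz} and the existence of a scale satisfying~\eqref{eq:critical}. The vectors are needed only in
Lemma~\ref{lem:scale}.

That lemma alone yields a single-scale embedding of the kind previously derived from the Arora--Rao--Vazirani theorem
in~\cite{CGR,ALN}. Given $\tau>0$, take $\lambda=32(\ln n)/\tau$. The random function $f_\lambda/(2\lambda)$ is always
$1$-Lipschitz. By~\eqref{eq:telescope}, the lemma applies to every pair with $d(u,v)\geq\tau$, so this function
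separates such a pair by at least $\tau/\sqrt{512\ln n}$ in root mean square.

We have proved only what the Max Cut theorem requires. The results of~\cite{CNR} are more general: they construct
random zero sets, and they cover all metrics that embed quasisymmetrically into a Hilbert space. We also do not revisit
the results of~\cite{MMV} on Multiway Cut, weak stability, or hardness.

\appendix
\section{Solving the SDP Approximately}\label{sec:precision}

Here we complete the proof of Corollary~\ref{cor:algorithm} for rational weights, which we scale to be integers. Let
$D=\Dn$, assume that $\gamma\geq2D$, and put $\varepsilon=2^{-19}/n$. Theorem~\ref{thm:embedding} gives
$8D\varepsilon\leq1$.

The feasible Gram matrices form a bounded convex set. Within the space of symmetric matrices with unit diagonal, this
set contains the ball of radius $1/(3n)$ around the identity. So the ellipsoid method~\cite{GLS} finds, in polynomial
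time, a feasible Gram matrix whose value $\mathrm{val}$ is within $\varepsilon$ of the SDP optimum. Fix a vertex $u_0$,
and let $U=\{u:\langle\bar u,\bar u_0\rangle>0\}$. The algorithm outputs $(U,\bar U)$ if this cut has weight at least
$\mathrm{val}$, and outputs $\perp$ otherwise.

Any cut that it outputs has weight at least $\OPT-\varepsilon$. Since the weights are integers, that cut is maximum.

Now suppose that the instance is $\gamma$-stable, and use the notation from the proof of Theorem~\ref{thm:integral}.
By~\eqref{eq:stable}, each $W^+(\delta_A)$ is a positive integer and $D\,W^-(\delta_A)\leq W^+(\delta_A)/2$. Hence each
bracket in~\eqref{eq:loss} is at least $1/2$. It follows that $\mathrm{val}\leq\OPT$ and
$\sum_Ac_A\leq8(\OPT-\mathrm{val})\leq8\varepsilon$. So for all $u$ and $v$ we have $d(u,v)\leq D\sum_Ac_A\leq1$, and
thus $\langle x_u,x_v\rangle>0$. Therefore $U$ is the side of $(S,\bar S)$ that contains $u_0$. This cut has weight
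$\OPT\geq\mathrm{val}$, so the algorithm outputs it.

\end{document}
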